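\documentclass[twoside,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\JJ}{\mathcal J}
\newcommand{\EE}{\mathbb E}
\newcommand{\XX}{\mathbb X}
\newcommand{\ff}{\mathfrak f}
\newcommand{\af}{\mathfrak a}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Large deviations and moments of Dirichlet $L$-functions]{Large deviations and moments of cubic, quartic and sextic Dirichlet $L$-functions}
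\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the primitive cubic, quartic or sextic Dirichlet characters of conductor at most $X$ for which $|L(1/2,\chi)|\ge(\log X)^k$. We show unconditionally that their number has the order of magnitude $X(\log X)^{-k^2}(\log\log X)^{-1/2}$ for $0<k<1$, and is at least of this order for $0<k<2$. Under the generalized Riemann hypothesis (GRH) we obtain the order of magnitude for every $k>0$. As an application, we deduce unconditional sharp lower bounds for the $2k$-th moment for all $k>0$, and matching upper bounds for $0<k\le1$.
\end{abstract}

\maketitle

\section{Introduction}

The moments of a family of $L$-functions measure how often its members are large. For the Riemann zeta function at height $t$ on the critical line, J. P. Keating and N. C. Snaith \cite{KS} conjectured that the $2k$-th moment is asymptotic to an explicit multiple of $(\log t)^{k^2}$. Lower bounds of this order are known for all $k>0$; see W. Heap and K. Soundararajan \cite{HS}. Upper bounds are due to W. Heap, M. Radziwi{\l\l} and K. Soundararajan \cite{HRS} for $k\le2$. For all $k$ they were proved under the Riemann hypothesis by A. J. Harper \cite{Harper}, who refined a method of Soundararajan \cite{Sound}.

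A finer problem is to find the frequency of the large values themselves. L.-P. Arguin and E. Bailey \cite{AB1,AB2} showed that $|\zeta(\half+it)|$ exceeds $(\log t)^k$ with frequency $\asymp(\log t)^{-k^2}(\log\log t)^{-1/2}$ when $0<k<2$. Arguin and N. Creighton \cite{AC} obtained such upper bounds for the characters to a large modulus. Estimates of this kind give the moment bounds by integration, whereas moment bounds alone do not detect the factor $(\log\log t)^{-1/2}$.

Less is known for Dirichlet characters of a fixed order greater than two. S. Baier and M. P. Young \cite{BY} evaluated the first moment of the cubic family and bounded its second moment by $X^{6/5+\eps}$. The quartic and sextic first moments were evaluated by P. Gao and L. Zhao \cite{GZ1,GZ2} under the Lindel\"of hypothesis, and Z. Hong \cite{Hong1,Hong2} has sharpened the three formulas under GRH. In \cite{GZ}, Gao and Zhao proved under GRH that the $2k$-th moments of the cubic and quartic families have order $X(\log X)^{k^2}$ for all $k\ge0$. Without GRH they obtained the lower bound for $k\ge1/2$, assuming the Lindel\"of hypothesis in the quartic case. Over fields containing the relevant roots of unity, second moments with a power saving are now available \cite{DDDS,CDD,DIPP,dF}, but those results do not cover the families over $\mathbb Q$. In this paper we sharpen the moment bounds of \cite{GZ} to estimates for the frequency of large values, and we remove the hypotheses in part of the range.

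To state the results, fix $r\in\{3,4,6\}$. Let $\FF$ be the set of characters $\chi$ of order $r$ modulo some $q$ prime to $r$ such that $\chi,\chi^2,\dots,\chi^{r-1}$ are all primitive. For $r=3,4$ these are the families of \cite{GZ}. Let $\FF(X)$ consist of those with $q\le X$, so that $\#\FF(X)\asymp X$. For large $X$ we put
\[
T=\log\log X,\qquad \NN(V,X)=\#\{\chi\in\FF(X):\ \log|L(\half,\chi)|\ge V\}.
\]
Our approach rests on the following mean square estimate.

\begin{theorem}\label{thm:ms}
For every $\eps>0$ we have, uniformly for real $y$,
\[
\sum_{\chi\in\FF(X)}\Big|\sum_{m\ge1}\frac{\chi(m)}{\sqrt m}e^{-(\log m-y)^2/2}\Big|^2\ll_\eps X(\log X)^\eps .
\]
\end{theorem}

The proof adapts the recursion that X. Li \cite{Li} devised for quadratic twists of modular $L$-functions, which builds on work of D. R. Heath-Brown \cite{HB}. Li enlarges his family by squares. Here their role is played by rational integers inside an imaginary quadratic field. With the aid of this method we prove the following lower bound.

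\begin{theorem}\label{thm:lower}
Fix $0<\delta<1/2$. There is a constant $C=C(\delta)$ such that, uniformly for $\delta T\le V\le(2-\delta)T$,
\[
\#\{\chi\in\FF(X):\ V\le\log|L(\half,\chi)|\le V+C\}\gg_\delta\frac X{\sqrt T}\,e^{-V^2/T}.
\]
Under GRH the same holds for $|V|\le T/\delta$.
\end{theorem}

In the other direction we have the following.

\begin{theorem}\label{thm:upper}
Fix $0<\delta<1/2$. Uniformly for $\delta T\le V\le(1-\delta)T$,
\[
\NN(V,X)\ll_\delta X\frac{\sqrt T}{V+\sqrt T}\,e^{-V^2/T}.
\]
Under GRH the same holds for $0\le V\le T/\delta$.
\end{theorem}

Together these give our main result.

\begin{theorem}\label{thm:main}
Fix $0<\delta<1/2$. The estimate
\[
\NN(V,X)\asymp_\delta\frac X{\sqrt T}\int_V^\infty e^{-u^2/T}\,du
\]
holds unconditionally for $\delta T\le V\le(1-\delta)T$, and under GRH for $0\le V\le T/\delta$. In particular,
\[
\#\{\chi\in\FF(X):\ |L(\half,\chi)|\ge(\log X)^k\}\asymp_k\frac X{(\log X)^{k^2}\sqrt{\log\log X}}
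\]
unconditionally for $0<k<1$, and under GRH for all $k>0$.
\end{theorem}

The main difficulty is that we cannot compute the second moment with a mollifier of length $X^c$, for any $c>0$. We therefore cut the approximate functional equation into pieces of length about $X^{1/2}e^{-H}$, and give each piece its own mollifier of length less than $e^H$. These mollifiers are truncated exponentials, as in \cite{RS,HRS,HS}. For the lower bound we also keep the sums over primes close to their expected path, an idea taken from \cite{ABR,AB1,AB2}.

We end the introduction with the consequence for moments.

\begin{theorem}\label{thm:mom}
Unconditionally, $\sum_{\chi\in\FF(X)}|L(\half,\chi)|^{2k}$ is $\gg_kX(\log X)^{k^2}$ for every $k>0$, and is $\asymp_kX(\log X)^{k^2}$ for $0<k\le1$.
\end{theorem}

One would like Theorem \ref{thm:main} without GRH in the whole range $0\le V\le T/\delta$, and we do not achieve this. The case $V=0$ would give an unconditional positive proportion of non-vanishing. The upper bound for $V\ge T$ appears to need more than a second moment.

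\section{Preliminaries}

The letter $p$ denotes a rational prime. Implied constants may depend on the small positive number $\eps$.

\subsection{Residue symbols}
Let $\OO$ be the ring of integers of $K=\mathbb Q(e^{2\pi i/r})$, let $N$ be the norm, and let $\OO'$ be the set of elements prime to $r$. For $n\in\OO'$ put $\chi_n(m)=(m/n)_r$. The family $\FF$ consists of the $\chi_n$ with $N(n)>1$ square-free. Such a character has conductor $N(n)$ and determines $n$ up to a unit; see \cite[Lemma 2.1]{BY} and \cite[Lemma 2.2]{GZ2}.

For any $n\in\OO$ and $m\ge1$, put $\xi_n(m)=(n/m)_r$ if $(m,r)=1$, and $\xi_n(m)=0$ otherwise. There is a power $c_0$ of $r$ with the following properties.
\begin{enumerate}
\item[(C1)] For $n\in\OO'$ and $(m,r)=1$ we have $\chi_n(m)=\nu_n(m)\xi_n(m)$, where $\nu_n$ is a Dirichlet character modulo $c_0$. Both $\nu_n$ and the values $\chi_n(p)$ for $p\mid r$ depend only on $n$ modulo $c_0$. If $n$ divides a power of $r$, then $\xi_n$ is a character modulo $c_0$.
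\item[(C2)] If $d,m$ are coprime rational integers and $(d,r)=1$, then $(m/d)_r=1$.
\item[(C3)] For $a,b\ge1$, the map $n\mapsto\chi_n(a)\overline\chi_n(b)$ is a character modulo $c_0ab$. It is principal if and only if $a/b$ is the $r$-th power of a rational number.
\end{enumerate}
Here (C1) is the power reciprocity law with its supplement \cite[Chapter VI, \S8]{Neu}. For (C2), conjugate split primes give conjugate symbols, and an inert $p$ has $r\mid p+1$. For (C3), use Kummer theory and note that a positive rational which is an $r$-th power in $K$ has its real $r$-th root in $K\cap\mathbb R=\mathbb Q$.

For $f\ge1$ let $\mathcal H_f$ be the set of $s\ge1$ such that $p^2\mid s$ whenever $p\mid s$ and $p\nmid rf$. Write $s^*$ for the product of these primes. Then
\begin{equation}\label{eq:H}
s^*\le\sqrt s,\qquad\sum_{s\in\mathcal H_f}s^{-1/2-\eps}\ll f^\eps .
\end{equation}
Let $\nu$ be a Dirichlet character modulo $f$, not necessarily primitive. For $n\ne0$ we write
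\begin{equation}\label{eq:qs}
N(n)=qs,\qquad q=\prod_{p\|N(n),\ p\nmid rf}p,\qquad s\in\mathcal H_f .
\end{equation}
By (C1), $\nu\xi_n$ is a character modulo $c_0fs^*q$. As $r>2$, the number $q$ divides the conductors of both $\nu\xi_n$ and its square.

Call $n\ne0$ \emph{primitive} if no rational prime divides it. If $n=dn'$ with $d\ge1$ and $n'$ primitive, then by (C2) the character $\xi_n$ is $\xi_{n'}$ times the principal character modulo $d$. If $\nu\xi_n$ is principal, then the part of the ideal $(n')$ prime to $rf$ is an $r$-th power. Summing $(Y/N(n'))^{1/2}$ over these $n'$ gives
\begin{equation}\label{eq:princ}
\#\{n:\ 0<N(n)\le Y,\ \nu\xi_n\text{ principal}\}\ll f^\eps\sqrt Y .
\end{equation}

\subsection{Poisson summation}
Let $\langle n,h\rangle$ be the determinant of $n,h\in\OO$ in a fixed $\mathbb Z$-basis. For a function $\varphi$ on $\OO$ with period $c\in\mathbb N$, put
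\[
\widehat\varphi(h)=c^{-2}\sum_{n\bmod c}\varphi(n)e^{2\pi i\langle n,h\rangle/c},\qquad\Av[\varphi]=\widehat\varphi(0).
\]
We apply $\Av$ to series term by term. For $\Phi\in C_c^\infty(\mathbb R)$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\sum_{n\in\OO}\varphi(n)\Phi\Big(\frac{N(n)}Q\Big)=Q\sum_{h\in\OO}\widehat\varphi(h)\check\Phi\Big(\frac{QN(h)}{c^2}\Big).
\end{equation}
Here $\check\Phi$ and its derivatives decay rapidly on $[0,\infty)$, and $\check\Phi(0)$ is a positive multiple of $\int_0^\infty\Phi$.

We call $\varphi$ \emph{homogeneous modulo $c$} if it has period $c$ and $\varphi(dn)=\varphi(n)$ for all rational integers $d$ prime to $c$. Then $\widehat\varphi$ is also homogeneous. So, by the Chinese remainder theorem, the transform of a product of homogeneous functions with coprime moduli is the product of their transforms. By (C1) and (C2), the functions $\xi_n(p)$, $\nu_n$ and $\chi_n(p)$ of $n$ are homogeneous modulo $p$, $c_0$ and $\operatorname{lcm}(c_0,p)$ respectively. Functions on $\OO'$ are always extended by zero.

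\begin{lemma}\label{lem:gauss}
Let $p\nmid r$ and $\varphi(n)=\xi_n(p^a)\overline\xi_n(p^b)$ with $a+b\ge1$, regarded modulo $p$. Then $|\widehat\varphi(h)|\le1$ always, and $|\widehat\varphi(h)|\le3/p$ if $p\nmid h$. If $a+b=1$, then $\widehat\varphi=\varphi/p$.
\end{lemma}

\begin{proof}
The function $\varphi$ vanishes at $0$ and is constant on each of the $p+1$ punctured lines $l$ of $\OO/p\OO$. If $p\nmid h$, summing line by line gives $p^2\widehat\varphi(h)=p\varphi(h)-\sum_l\varphi(l)$. If $a+b=1$, then $\varphi$ is a non-principal character, so $\sum_l\varphi(l)=0$ and $\widehat\varphi(0)=0$.
\end{proof}

\subsection{Smoothed character sums}
Let $G(x)=e^{-x^2/2}/\sqrt{2\pi}$. For a Dirichlet character $\chi$ and real $y,t$, put
\[
B(\chi;y,t)=\sum_{m\ge1}\frac{\chi(m)}{m^{1/2+it}}G(\log m-y)=\frac1{2\pi i}\int_{(2)}L(\half+it+u,\chi)e^{uy+u^2/2}\,du .
\]
We write $\BB=|B|^2$ and $B(\chi;y)=B(\chi;y,0)$. Trivially $B\ll e^{y/2}$. For a function $S(y,t)\ge0$ define
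\[
S^*(y,t)=\iint S(y+x,t+v)\,\mathfrak m(x,v)\,dx\,dv,\qquad\mathfrak m(x,v)=\frac{\min(1,e^{-20x})}{(1+x^2)(1+|v|)^{10}} .
\]
Call a function of $(y,t)$ \emph{tempered} if the shift by $(x,v)$ multiplies it by $O(\max(1,e^{10x})(1+|v|)^4)$. A tempered upper bound for $S$ is, up to a constant, also an upper bound for $S^*$.

\begin{lemma}\label{lem:mult}
Let $\Psi$ be holomorphic near the strip $0\le\Re u\le20$, with $|\Psi^{(a)}(u)|\le M(1+|u|)^{-12}$ there for $a\le2$. Then
\[
\Big|\int_{(2)}L(\half+it+u,\chi)e^{uy}\Psi(u)\,du\Big|^2\ll M^2\BB^*(\chi;y,t).
\]
Likewise, if $|\partial_1^a\partial_2^b\Psi(u_1,u_2)|\le M(1+|u_1|)^{-12}(1+|u_2|)^{-12}$ for $a,b\le2$, then the corresponding double integral with two $L$-functions has square $\ll M^2\BB^*(\chi_1;y_1,t_1)\BB^*(\chi_2;y_2,t_2)$.
\end{lemma}

\begin{proof}
The integral equals $\sum_m\chi(m)m^{-1/2-it}g(\log m-y)$, where $g(z)=\int_{(2)}\Psi(u)e^{-uz}du$. Moving to $\Re u=0$ or $20$ and integrating by parts twice gives $g^{(a)}(z)\ll M\mathfrak m(z,0)$ for $a\le10$. Hence
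\[
\kappa(x,v):=\int g(z)G(z-x)e^{ivz}\,dz\ll M\mathfrak m(x,v).
\]
By Fourier inversion, $2\pi\|G\|_2^2\,g(z)=\iint\kappa(x,v)e^{-ivz}G(z-x)\,dx\,dv$. The integral is therefore
\[
\ll M\iint|B(\chi;y+x,t+v)|\,\mathfrak m(x,v)\,dx\,dv ,
\]
and we apply the Cauchy--Schwarz inequality. For the double integral, carry out each step in both variables.
\end{proof}

\begin{lemma}\label{lem:fe}
\textup{(i)} Let $\chi'$ be $\chi$ times the principal character modulo $d$, and put $\varsigma(d)=\prod_{p\mid d}(1-p^{-1/4})^{-2}$. Then $\BB(\chi';y,t)\ll\varsigma(d)\BB^*(\chi;y,t)$ and $\BB(\chi;y,t)\ll\varsigma(d)\BB^*(\chi';y,t)$.

\textup{(ii)} Let $\chi$ be non-principal, of conductor $c$ and of modulus at most $Y$. Then
\[
\BB(\chi;y,t)\ll(Y/c)^\eps\,\BB^*\big(\chi;\log(Y(1+|t|))-y,\,t\big).
\]
\end{lemma}

\begin{proof}
For (i), apply Lemma \ref{lem:mult} to $\Psi(u)=e^{u^2/2}\prod_{p\mid d}(1-\chi(p)p^{-1/2-it-u})^{\pm1}$. Its derivatives are bounded by Cauchy's estimate in $\Re u\ge-1/4$.

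For (ii), move the integral for $B$ to $\Re u=-2$ and replace $u$ by $-u$. Let $\psi$ be the primitive character inducing $\chi$, and let $\chi(-1)=(-1)^\af$ with $\af\in\{0,1\}$. The functional equation, with $\epsilon(\psi)=i^{-\af}\tau(\psi)/\sqrt c$, gives
\[
\frac{L(\half+it-u,\chi)}{L(\half-it+u,\overline\chi)}=\epsilon(\psi)\Big(\frac c\pi\Big)^{u-it}\frac{\Gamma(\frac14+\frac{\af-it+u}2)}{\Gamma(\frac14+\frac{\af+it-u}2)}\prod_p\frac{1-\psi(p)p^{-1/2-it+u}}{1-\overline\psi(p)p^{-1/2+it-u}} .
\]
Here $p$ runs over the primes dividing the modulus but not $c$, and their product is at most $Y/c$. By Stirling's formula, the right side divided by $(Y(1+|t|))^u$ is $\ll(Y/c)^{2\eps}(1+|u|)^{22}$ for $-\eps\le\Re u\le21$. Now use Cauchy's estimate, Lemma \ref{lem:mult} and the identity $\BB^*(\overline\chi;y,-t)=\BB^*(\chi;y,t)$.
\end{proof}

\subsection{The approximate functional equation}
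Let $\chi$ be primitive modulo $q>1$. By \cite[Theorem 5.3]{IK} with the test function $e^{u^2/2}$,
\begin{equation}\label{eq:afe1}
|L(\half,\chi)|\le2\Big|\int B(\chi;y)\mathcal V_\af\Big(\frac{e^y}{\sqrt q}\Big)dy\Big|,\qquad\mathcal V_\af(x)=\frac1{\Gamma(\frac14+\frac\af2)}\int_{\pi x^2}^\infty e^{-z}z^{\af/2-3/4}\,dz .
\end{equation}
Note that $\mathcal V_\af(x)=1+O(\sqrt x)$ and $\mathcal V_\af(x)\ll1/x$. Moving the contour in $\int_{(2)}L(\half+u,\chi)Y^ue^{u^2/2}du/u$ also gives, for $Y>0$,
\begin{equation}\label{eq:afe2}
L(\half,\chi)=\int_{-\infty}^{\log Y}B(\chi;y)\,dy+\epsilon(\chi)\sum_{m\ge1}\frac{\overline\chi(m)}{\sqrt m}\mathcal W_\af\Big(\frac{mY}q\Big),
\end{equation}
where
\[
\mathcal W_\af(x)=\frac1{2\pi i}\int_{(2)}\frac{\Gamma(\frac14+\frac{\af+u}2)}{\Gamma(\frac14+\frac{\af-u}2)}(\pi x)^{-u}e^{u^2/2}\frac{du}u .
\]
Each $x^a\mathcal W_\af^{(a)}(x)$ is bounded and decays rapidly as $x\to\infty$.

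\subsection{Zeros and bounds for $L$-functions}
Let $Z\ge16$. Call a character of modulus at most $Z$ \emph{regular} if it is non-principal and its $L$-function has no zero with $\Re s>0.999$ and $|\Im s|\le6Z$.

\begin{lemma}\label{lem:zeros}
The characters of modulus at most $Z$ that are not regular are induced by $O(Z^{1/100})$ primitive characters. If $\psi$ is regular modulo $c$, then $1/L(s,\psi)$ and $\prod_{p\mid c}(1-p^{-s})^{-1}$ are $\ll(\log\log Z)^{O(1)}$ for $\Re s\ge1-10^{-4}/\log\log Z$ and $|\Im s|\le5Z$.
\end{lemma}

\begin{proof}
By \cite[Theorem 12.2]{Mont}, for $\sigma\ge4/5$ the primitive characters of conductor at most $Z$ have in total $\ll Z^{6(1-\sigma)/\sigma}(\log Z)^{14}$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le6Z$. This gives the first claim.

The second is Littlewood's argument. The Borel--Carath\'eodory lemma gives $\log L(s,\psi)\ll\log Z$ for $\Re s\ge0.9995$ and $|\Im s|\le6Z-2$. Put $x=(\log Z)^{2500}$. In $\int_{(2)}\log L(s+w,\psi)\Gamma(w)x^w\,dw$, move the part with $|\Im w|\le Z/2$ to $\Re w=-0.0004$. In the stated region this yields
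\[
\log L(s,\psi)=\sum_p\psi(p)p^{-s}e^{-p/x}+O(1)\ll\log\log x .
\]
Also $\sum_{p\mid c}|p^{-s}|\ll\log\log x$, since $c$ has $O(\log Z)$ prime factors.
\end{proof}

Our only use of GRH is the following inequality of Soundararajan \cite{Sound}, in the form given in \cite[Section 2]{GZ}. For $\chi$ primitive modulo $q$ with $1<q\le X$, and $z\ge2$,
\begin{equation}\label{eq:sound}
\log|L(\half,\chi)|\le\Re\sum_{p^a\le z}\frac{\chi(p)^a}{a\,p^{a/2+a/\log z}}\frac{\log(z/p^a)}{\log z}+\frac{\log X}{\log z}+O(1).
\end{equation}

\section{Proof of Theorem \ref{thm:ms}}

Poisson summation leads out of the family $\FF$, so we work with all $n\in\OO$ and allow a twist. For a character $\nu$ modulo $f$ put $\ff=f(1+|t|)$ and
\[
S(Q,\nu;y,t)=\sum_{\substack{0<N(n)\le Q\\ \nu\xi_n\text{ non-principal}}}\BB(\nu\xi_n;y,t).
\]
Call a non-decreasing function $\Theta:(0,\infty)\to[1,\infty)$ \emph{admissible} if $\Theta(\lambda Q)\le\lambda\Theta(Q)$ for $\lambda\ge1$, and
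\[
S(Q,\nu;y,t)\le\Theta(Q)Q\ff^{3/2}\qquad\text{for all }Q,\nu,y,t .
\]
By the convexity bound, a large multiple of $1+Q$ is admissible. Fix $0<\eps_0\le1/2$ and put $\Lambda(Q)=(1+\log\max(1,Q))^{\eps_0}$. Let $\Theta$ be admissible and put $\Theta_1=\Lambda\Theta$, so that $\Theta_1(\lambda Q)\le\lambda^2\Theta_1(Q)$ for $\lambda\ge1$. The implied constants in this section do not depend on $\Theta$.

\subsection{The dual sum}
A \emph{test function} is a smooth $F$ on $\mathbb R^2$ all of whose derivatives are $O_E(e^{-E|x|})$ for every $E$. Our estimates are uniform over test functions for which these constants are fixed. Put $R=e^{y_1+y_2}$ and
\[
D(\chi)=\sum_{m_1,m_2\ge1}\frac{\chi(m_1)\overline\chi(m_2)}{m_1^{1/2+it}m_2^{1/2-it}}F(\log m_1-y_1,\log m_2-y_2).
\]
Let $D_c(\chi)$ be the part of this sum in which $m_1m_2$ is square-free and prime to $c$.

\begin{lemma}\label{lem:dual}
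For $Y>0$, and with $F$ allowed to depend on $h$, we have
\[
\sum_{0<N(h)\le Y}|D_c(\nu\xi_h)|\ll c^{1/10}\Big(\Theta_1(Y)Y\ff^{8/5}+f^{1/10}\sqrt{YR}\Big).
\]
\end{lemma}

\begin{proof}
We may assume $Y\ge1$. Trivially $D_c\ll\sqrt R$, so \eqref{eq:princ} disposes of the principal characters.

Let $\chi=\nu\xi_h$ be non-principal. Put $s_1=\half+it+u_1$, $s_2=\half-it+u_2$ and $\widetilde F(u)=\iint F(x)e^{u\cdot x}dx$. Then
\[
D_c(\chi)=\frac1{(2\pi i)^2}\int_{(2)}\int_{(2)}L(s_1,\chi)L(s_2,\overline\chi)\,\mathcal E(u)\widetilde F(u)e^{u_1y_1+u_2y_2}\,du_1du_2 .
\]
With $\alpha=\chi(p)p^{-s_1}$ and $\beta=\overline\chi(p)p^{-s_2}$, the Euler factor of $\mathcal E$ is $(1-\alpha)(1-\beta)$ for $p\mid c$. For $p\nmid c$ it is
\[
(1+\alpha+\beta)(1-\alpha)(1-\beta)=1-\alpha^2-\beta^2-\alpha\beta+\alpha^2\beta+\alpha\beta^2 .
\]
Hence
\[
\mathcal E(u)=\frac{\mathcal E_0(u)}{L(2s_1,\chi^2)L(2s_2,\overline\chi^2)L(1+u_1+u_2,\chi\overline\chi)},
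\]
where $\mathcal E_0$ is holomorphic and $\ll c^{1/10}$ for $\Re u_1,\Re u_2\ge-1/10$. Put $Z=16c_0Y\ff$.

Suppose that $\chi^2$ is regular. We bound the derivatives of $\mathcal E$ on $\Re u_1,\Re u_2\ge0$. For the Euler factors missing from $L(s,\chi\overline\chi)$, and for $1/L(s,\chi^2)$ with $|\Im s|\le4Z$, we use Lemma \ref{lem:zeros} and Cauchy's estimate. For $1/\zeta(s)$, and for $1/L(s,\chi^2)$ with $|\Im s|>4Z$, the classical zero-free region gives derivatives $\ll(\log(2+|s|))^{O(1)}$; see \cite[Theorems 6.7 and 11.4]{MV}. In these last two cases $|s|\ll1+|u_1|+|u_2|$, so the decay of $\widetilde F$ absorbs the loss. Thus Lemma \ref{lem:mult} applies to $\mathcal E\widetilde F$ with
\[
M\ll c^{1/10}(\log\log Z)^{O(1)}\ll c^{1/10}\Lambda(Y)\ff^{1/10}.
\]
By Cauchy--Schwarz and admissibility, these $h$ contribute $\ll c^{1/10}\Theta_1(Y)Y\ff^{8/5}$.

For the remaining $h$, write $N(h)=qs$ as in \eqref{eq:qs}. Since $q$ divides the conductor of $\chi^2$, it takes $O(Z^{1/100+\eps})$ values. Moving to $\Re u_1=\Re u_2=1/4$ and using the convexity bound gives
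\[
D_c(\chi)\ll c^{1/10}Z^\eps R^{1/4}(\ff q\sqrt s)^{1/4}.
\]
Each norm arises from $O(Z^\eps)$ elements $h$. Summing over $s\le Y/q$ by \eqref{eq:H}, we get a contribution
\[
\ll c^{1/10}Z^{1/50}R^{1/4}\ff^{1/4}Y^{5/8}\ll c^{1/10}(Y\ff)^{1/2}(YR)^{1/4}\le c^{1/10}\big(Y\ff+\sqrt{YR}\big).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:poisson}
Let $\varphi$ be homogeneous modulo $\ell$ with $|\varphi|\le1$, and fix $\Phi\in C_c^\infty(\mathbb R)$. Then
\[
\sum_{n\in\OO}\varphi(n)D(\nu\xi_n)\Phi\Big(\frac{N(n)}Q\Big)=\check\Phi(0)Q\Av[\varphi(n)D(\nu\xi_n)]+O\Big(\ell^7\Theta_1\Big(\frac{R^2}Q\Big)R\ff^{8/5}+\ell^7f^{1/10}\sqrt{QR}\Big).
\]
If $\varphi$ is supported on $\OO'$, the same holds with $\chi_n$ in place of $\nu\xi_n$ and with $f=1$.
\end{proposition}

\begin{proof}
We may assume $c_0\mid\ell$. For the second assertion, split $\varphi$ according to the value $\nu$ of $\nu_n$. In either case, the value of the character at $p\mid\ell$ is homogeneous modulo $\ell$ as a function of $n$, and its value at $p\nmid\ell$ is $\nu\xi_n(p)$. We use only these two facts.

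Write $m_i=g_im_i'$, where $m_1'm_2'$ is the product of the primes $p\nmid\ell$ with $p\|m_1m_2$. Then $g=g_1g_2\in\mathcal H_\ell$. Apply \eqref{eq:poisson} with modulus $\ell g^*m_1'm_2'$. The term $h=0$ gives the main term. By Lemma \ref{lem:gauss}, the Fourier transform at $h$ is
\[
\gamma(h)\frac{\nu\xi_h(m_1')\overline{\nu\xi_h}(m_2')}{m_1'm_2'},\qquad|\gamma(h)|\ll\frac{g^\eps}{g^*}\sum_{d\mid g^*,\ d\mid h}d ,
\]
where $\gamma$ depends on $g_1,g_2$ but not on $m_1',m_2'$.

Put $R_g=R/g$ and $Y_g=(\ell g^*R_g)^2/Q$. The sum over $m_1',m_2'$ is $R_g^{-1}D_{\ell g}(\nu\xi_h)$, formed with $y_i-\log g_i$ in place of $y_i$ and with the function
\[
F(x_1,x_2)e^{-x_1-x_2}\check\Phi\big(e^{-2x_1-2x_2}N(h)/Y_g\big).
\]
This function is $(1+N(h)/Y_g)^{-10}$ times a test function, uniformly in all parameters. If $h=dh'$ with $d\mid g^*$, then $D_{\ell g}(\nu\xi_h)=D_{\ell g}(\nu\xi_{h'})$. We apply Lemma \ref{lem:dual} to dyadic ranges of $N(h')$. The terms $h\ne0$ then contribute
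\begin{align*}
&\ll\sum_{g\in\mathcal H_\ell}\frac{Q(\ell g)^{1/9}}{\sqrt g\,g^*R_g}\sum_{d\mid g^*}d\Big(\Theta_1(Y_g)\frac{Y_g}{d^2}\ff^{8/5}+f^{1/10}\frac{\sqrt{Y_gR_g}}d\Big)\\
&\ll\sum_{g\in\mathcal H_\ell}\frac{(\ell g)^{1/5}}g\Big(\ell^2\Theta_1(Y_g)R\ff^{8/5}+\ell f^{1/10}\sqrt{QR}\Big).
\end{align*}
Since $\Theta_1(Y_g)\le\ell^4\Theta_1(R^2/Q)$, the result follows from \eqref{eq:H}.
\end{proof}

\subsection{Completion of the proof}
Take $\varphi=1$, $F(x)=G(x_1)G(x_2)$ and $y_1=y_2=y$, so that $R=e^{2y}$. Let $\Phi\ge0$ equal $1$ on $[0,1]$. Only the pairs $(m_1,m_2)=(ma^r,mb^r)$ contribute to the main term, which is therefore $O(Q)$. Hence
\begin{equation}\label{eq:S1}
S(Q,\nu;y,t)\ll Q+\Theta_1(R^2/Q)R\ff^{8/5},
\end{equation}
and the right side is tempered.

Next we enlarge the family. Let $\Delta\ge1$, let $n'$ be primitive, and suppose that $d_0=\sqrt{Q/N(n')}\ge1$. The function $\varsigma$ has bounded mean value, so $\varsigma(d)\ll1$ for at least half of the $d\le\Delta d_0$. Both parts of Lemma \ref{lem:fe}(i) give
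\[
\sum_{d\le d_0}\BB(\nu\xi_{dn'};y,t)\ll d_0\BB^*(\nu\xi_{n'};y,t)\ll\frac1\Delta\sum_{d\le\Delta d_0}\BB^{**}(\nu\xi_{dn'};y,t).
\]
Summing over $n'$, we get $S(Q,\nu;y,t)\ll\Delta^{-1}S^{**}(Q\Delta^2,\nu;y,t)$. Choose $\Delta^2=1+\Theta_1(R/\ff)R\ff^{8/5}/Q$. Then $R^2/(Q\Delta^2)\le R/\ff$, and \eqref{eq:S1} gives the tempered bound
\begin{equation}\label{eq:S2}
S(Q,\nu;y,t)\ll Q+\big(\Theta_1(R/\ff)QR\ff^{8/5}\big)^{1/2}.
\end{equation}

We claim that, for every $y$,
\begin{equation}\label{eq:S3}
S(Q,\nu;y,t)\ll\Theta_1(Q)^{1/2}Q\ff^{3/2}.
\end{equation}
For $R\le Q\ff$ this follows from \eqref{eq:S2}. Let $R>Q\ff$. By a dyadic decomposition it is enough to treat the terms with $Q/2<N(n)\le Q$. Write $n=n_0n_1$ with $N(n_0)=s$ and $N(n_1)=q$ as in \eqref{eq:qs}. The character $\nu_0=\nu\xi_{n_0}$ has modulus $f_0=c_0fs^*$, and $\ff_0=f_0(1+|t|)\ll\ff\sqrt s$. The character $\nu\xi_n=\nu_0\xi_{n_1}$ has modulus at most $f_0Q/s$ and conductor at least $Q/(2s)$.

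By Lemma \ref{lem:fe}(ii), the terms with a given $n_0$ contribute $\ll f_0^\eps S^*(Q/s,\nu_0;y',t)$, where
\[
R':=e^{2y'}=\frac{\ff_0^2Q^2}{s^2R}\ll\frac{Q\ff}s,\qquad\frac{R'}{\ff_0}\ll Q .
\]
By \eqref{eq:S2} this contribution is $\ll f_0^\eps\Theta_1(Q)^{1/2}Q\ff^{13/10}s^{-3/5}$. Summing over $n_0$ by \eqref{eq:H} proves \eqref{eq:S3}.

Thus there is a constant $C_1\ge1$, depending only on $\eps_0$, such that $C_1(\Lambda\Theta)^{1/2}$ is admissible whenever $\Theta$ is. The iterates of this operation converge pointwise to $C_1^2\Lambda$, which is therefore admissible. By (C1) and Lemma \ref{lem:fe}(i) with $d=r$, we conclude that
\begin{equation}\label{eq:ms}
\sum_{\substack{n\in\OO',\ N(n)\le X\\ \chi_n\text{ non-principal}}}|B(\chi_n;y)|^2\ll X(\log X)^{\eps_0}.
\end{equation}
This contains Theorem \ref{thm:ms}.\qed

\begin{corollary}\label{cor:poisson}
Let $\varphi$ be homogeneous modulo $\ell$ and supported on $\OO'$, with $|\varphi|\le1$. Let the pair $(D(\chi),R)$ be one of
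\[
\big(B(\chi;y_1)\overline{B(\chi;y_2)},\,e^{y_1+y_2}\big),\qquad\big(B(\chi;y),\,e^y\big),\qquad(1,1).
\]
If $R\le X$, then
\[
\sum_n\varphi(n)D(\chi_n)\Phi\Big(\frac{N(n)}X\Big)=\check\Phi(0)X\Av[\varphi(n)D(\chi_n)]+O\big(\ell^7\sqrt{XR}\log X\big).
\]
\end{corollary}

\begin{proof}
Use Proposition \ref{prop:poisson} with $\Theta=C_1^2\Lambda$ and $t=0$. To force $m_i=1$, take $y_i=0$ and a test function supported in $|x_i|<\log2$.
\end{proof}

\section{Localized mean values}

From now on, sums over $\chi$ run over $\FF(X)\setminus\FF(X/2)$. This is enough for Theorems \ref{thm:lower} and \ref{thm:upper}. Indeed $\delta$ is arbitrary, $\#\FF(\sqrt X)\ll\sqrt X$, and replacing $X$ by a number in $[\sqrt X,X]$ changes $T$ by $O(1)$. Implied constants may depend on $\delta$, and all estimates are uniform for real $k$ with $|k|\le1/\delta$. We put
\[
\ZZ=Xe^{k^2T}/\sqrt T .
\]

\subsection{The random model}
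Let $\varrho_p\in[0,1]$ satisfy $\varrho_p=1+O(1/p)$. Let $\XX$ be completely multiplicative, with independent values $\XX(p)$. Each $\XX(p)$ is a uniformly chosen $r$-th root of unity with probability $\varrho_p$, and is $0$ otherwise. Then $\EE[\XX(a)\overline\XX(b)]=\prod_{p\mid ab}\varrho_p$ if $a/b$ is an $r$-th power, and it vanishes otherwise. Inside an expectation, $\chi$ is always replaced by $\XX$.

If $\varrho_p$ is the proportion of $n\in\OO'$ prime to $p$, then (C3) gives
\begin{equation}\label{eq:model}
\Av[\chi_n(a)\overline\chi_n(b)]=\Av[\mathbf 1_{\OO'}]\,\EE[\XX(a)\overline\XX(b)].
\end{equation}
Section \ref{sec:lower} uses a second choice of $\varrho_p$. For any choice we have $\EE\XX(p)=\EE\XX(p)^2=0$. So for bounded complex $a_p,b_p,a_p',b_p'$, a function of $\XX(p)$ of the form
\begin{equation}\label{eq:fp}
\mathbb Y_p=\exp\Big(\frac{a_p\XX(p)+b_p\overline\XX(p)}{\sqrt p}+\frac{a_p'\XX(p)^2+b_p'\overline\XX(p)^2}p+O(p^{-3/2})\Big)
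\end{equation}
satisfies
\begin{equation}\label{eq:Efp}
\EE\mathbb Y_p=1+\frac{a_pb_p}p+O(p^{-3/2}).
\end{equation}

\subsection{Sums over primes}
Let $j_0$ be an integer that is large in terms of $\delta$. Put $H_j=e^{-j^2}\log X$ and $z_j=e^{H_j}$. Let $J$ be the largest integer with $z_{J+1}\ge j_0$, so that $J=\sqrt T+O(1)$. The \emph{blocks} are $\mathscr I_j=(z_{j+1},z_j]$ for $j_0\le j<J$, and $\mathscr I_J=(j_0,z_J]$. By Mertens' theorem,
\[
j\le\sigma_j:=\sum_{p\in\mathscr I_j}\frac1p\le5j,\qquad\tau_m:=\sum_{m\le j\le J}\sigma_j=T-m^2+O(1)\quad(j_0\le m\le J).
\]
Define
\[
\PP_j=\sum_{p\in\mathscr I_j}\frac{\chi(p)}{\sqrt p},\quad x_j=2\Re\PP_j,\quad\ell_j=2j^{12},\quad\QQ_j=\Big(\frac{2|\PP_j|}{j^7}\Big)^{\ell_j},\quad E_j(z)=\sum_{0\le a\le\ell_j}\frac{z^a}{a!}.
\]
Call $j$ \emph{good} for $\chi$ if $|\PP_j|\le j^7$, and \emph{bad} otherwise. Put
\[
U_m=\sum_{j\ge m,\ j\text{ good}}x_j,\qquad U=U_{j_0},\qquad\QQ=\prod_{j\text{ bad}}\QQ_j\ge1 .
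\]
Note that $|U-U_m|\le2m^8$. If $|z|\le3j^4|\PP_j|$, the exponential series shows that
\begin{equation}\label{eq:E}
|E_j(z)-e^z|\le e^{-\ell_j}\quad(j\text{ good}),\qquad|E_j(z)|\le\Big(\frac{|\PP_j|}{j^7}\Big)^{\ell_j}e^{3j^{11}}\le\frac{\QQ_j}j\quad(j\text{ bad}).
\end{equation}

In the model, Hoeffding's inequality gives $\EE|\PP_j|^{2a}\le(C_2ja)^a$ with $C_2$ absolute. Hence $\EE\QQ_j^{16}\le e^{-16\ell_j}$, and this also bounds the probability that $j$ is bad. Moreover $\EE e^{\lambda|\PP_j|}=e^{O(j)}$ for bounded $\lambda$. If $|z|\le3j^4|\PP_j|$ and $|\Re z|\le3|\PP_j|/\delta$, then \eqref{eq:E} and H\"older's inequality give
\begin{equation}\label{eq:EL4}
\big(\EE|E_j(z)-e^z|^4\big)^{1/4}\le e^{-j^3},\qquad\big(\EE\QQ_j^{16}\big)^{1/2}\le e^{-j^3}.
\end{equation}

For $j_0\le m\le J$, a set $\JJ\subset\{m,\dots,J\}$, and real $v,\alpha$ with $|\alpha|\le1+1/\delta$, put
\[
W=\prod_{j\in\JJ}\QQ_j^8\cdot\Big|\int_{-1}^1e^{-i\xi v}\prod_{j\ge m,\ j\notin\JJ}E_j\big((\tfrac\alpha2+i\xi)x_j\big)\,d\xi\Big|^2 .
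\]
Suppose that $\JJ$ is the set of bad indices $j\ge m$ for $\chi$. By \eqref{eq:E}, the inner product is $e^{(\alpha/2+i\xi)U_m}(1+\vartheta)$ with $|\vartheta|\le1/10$. Therefore
\begin{equation}\label{eq:Wlow}
W\gg e^{\alpha U_m}\prod_{j\in\JJ}\QQ_j^8\qquad\text{if }|U_m-v|\le1 .
\end{equation}

Since $\ell_j$ is even, $W$ is a polynomial in the $\PP_j$ and $\overline{\PP_j}$, of degree at most $8\ell_j$ in the $j$-th block. Expand it as $\sum c(a,b)\chi(a)\overline\chi(b)$. As $z_j\ge\exp(e^{2j})$, we find that
\begin{equation}\label{eq:length}
ab\le\Xi_m\ \text{ if }c(a,b)\ne0,\qquad\sum|c(a,b)|\ll\Xi_m,\qquad\Xi_m:=\prod_{j\ge m}z_j^{8\ell_j}\le\exp(20m^{12}H_m).
\end{equation}
As $j_0$ is large, $\Xi_m\le X^{1/20000}$ and $\Xi_m^8\le\exp(H_{m-1}/2)$.

\begin{lemma}\label{lem:model}
Let $\mathbb Y$ be a finite product of factors \eqref{eq:fp}, and set $a_p=b_p=0$ for the primes not occurring. Then
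\[
\EE[W\mathbb Y]\ll\prod_{j\in\JJ}e^{-j^2}\int_{-2}^2\exp\Big(\Re\sum_p\frac{(a_p+\beta_p)(b_p+\beta_p)}p\Big)d\omega ,
\]
where $\beta_p=\alpha+i\omega$ for $j_0<p\le z_m$, and $\beta_p=0$ otherwise.
\end{lemma}

\begin{proof}
Write $W$ as a double integral over $\xi,\xi'$, and put $\omega=\xi-\xi'$. The expectation factors over the blocks $j\ge m$ and the remaining primes. For the remaining primes we use \eqref{eq:Efp}.

Each block contributes a factor $e^{O(j)}$ to the claimed integrand. If $j\in\JJ$, its expectation is at most $e^{-j^3+O(j)}$ in modulus, by \eqref{eq:EL4} and H\"older's inequality. If $j\notin\JJ$, we may for the same reason replace the two truncated exponentials by $e^{(\alpha+i\omega)x_j}$, with an error $e^{-j^3+O(j)}$. Then \eqref{eq:Efp} applies. The relative errors are summable over $j$ and $p$.
\end{proof}

\subsection{Decomposition of the central value}
Put $\eta=\delta/10$, and let $I$ be the least integer with $H_I\le(\log X)^\eta$. Then $I^2=(1-\eta)T+O(\sqrt T)$ and $H_I\ge(\log X)^{\eta/2}$. Fix a smooth non-decreasing $\theta$ with $\theta(x)=0$ for $x\le1$ and $\theta(x)=1$ for $x\ge2$. Put
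\[
\theta_i(y)=\theta\Big(\frac{\half\log X-y}{H_i}\Big),\qquad w_i=\theta_{i+1}-\theta_i,\qquad A_i=\int B(\chi;y)w_i(y)\,dy\quad(0\le i<I).
\]
The function $w_i$ is supported where $H_{i+1}\le\half\log X-y\le2H_i$. By \eqref{eq:afe1},
\begin{equation}\label{eq:dec}
|L(\half,\chi)|\le2A_*+2\sum_{i<I}|A_i|,\qquad A_*=\int|B(\chi;y)|\,\Big|\mathcal V_\af\Big(\frac{e^y}{\sqrt q}\Big)-\theta_I(y)+\theta_0(y)\Big|\,dy .
\end{equation}
The term $\theta_0$ contributes $O(1)$ to $A_*$, by the trivial bound for $B$. Also $|\mathcal V_\af(e^y/\sqrt q)-\theta_I(y)|$ has a majorant, independent of $\chi$, with integral $O(H_I)$. So Theorem \ref{thm:ms} gives
\begin{equation}\label{eq:Astar}
\sum_\chi A_*^2\ll Xe^{3\eta T}.
\end{equation}

\subsection{The mean values}

\begin{proposition}\label{prop:local}
The following hold uniformly for real $v$.
\begin{enumerate}
\item[(a)] For $j_0\le m\le I+1$,
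\[
\sum_{|U_m-v|\le1}e^{kU_m}\prod_{j\ge m,\ j\text{ bad}}\QQ_j^8\ll\ZZ e^{-k^2m^2}.
\]
\item[(b)] For $0\le i<I$ and $m=\max(i+2,j_0)$,
\[
\sum_{|U_m-v|\le1}e^{(k-1)U_m}|A_i|^2\ll\ZZ e^{-k^2m^2+O(m)}.
\]
\item[(c)] Under GRH, for $Y\ge0$,
\[
\sum_{\substack{|U-v|\le1\\ \log|L(1/2,\chi)|\ge U/2+Y}}e^{kU}\ll\ZZ e^{-3Y/\delta}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In each case we fix the set $\JJ$ of bad indices $j\ge m$, taking $m=j_0$ in (c). We insert $W$ by \eqref{eq:Wlow}, and extend the sum by positivity to a smooth sum over all $n\in\OO'$. We then apply Corollary \ref{cor:poisson} with $\varphi(n)=\chi_n(a)\overline\chi_n(b)$ and $\ell=c_0ab$, followed by \eqref{eq:model}. There are at most $2^J=(\log X)^{o(1)}$ sets $\JJ$, and $\sum_\JJ\prod_{j\in\JJ}e^{-j^2+O(j)}\ll1$. Note also that $\tau_m\asymp T$.

\emph{Proof of} (a). Take $\alpha=k$. By \eqref{eq:length} the error term is $O(X^{2/3})$. Lemma \ref{lem:model} with $\mathbb Y=1$ gives
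\[
\EE W\ll\prod_{j\in\JJ}e^{-j^2}\int_{-2}^2e^{(k^2-\omega^2)\tau_m}d\omega\ll\prod_{j\in\JJ}e^{-j^2}\cdot\frac{e^{k^2\tau_m}}{\sqrt T}=:\Omega ,
\]
as required.

\emph{Proof of} (b). Take $\alpha=k-1$. On the support of $w_i(y_1)w_i(y_2)$ we have $\sqrt{XR}\le Xe^{-H_{i+1}}$. Since $H_{m-1}\le H_{i+1}$, the error term is
\[
\ll\Xi_m^8Xe^{-H_{i+1}}(\log X)^3\ll Xe^{-H_I/3},
\]
which is negligible. It remains to bound
\[
\EE[W|A_i|^2]=\frac1{(2\pi i)^2}\iint\mathcal D(u_1,u_2)\widetilde w_i(u_1)\widetilde w_i(u_2)e^{(u_1^2+u_2^2)/2}\,du_1du_2 ,
\]
where
\[
\widetilde w_i(u)=\int w_i(y)e^{uy}dy,\qquad\mathcal D(u_1,u_2)=\sum_{m_1,m_2}\frac{\EE[W\XX(m_1)\overline\XX(m_2)]}{m_1^{1/2+u_1}m_2^{1/2+u_2}} .
\]
The series converges absolutely for $\Re u_1,\Re u_2>0$, and we take both real parts equal to $1/\log X$. There $\widetilde w_i(u)\ll_EH_i(1+|u|H_m)^{-E}$ for every $E$.

Apply Lemma \ref{lem:model} to the partial Euler products of $\mathcal D$, with $a_p=p^{-u_1}$ and $b_p=p^{-u_2}$. Put $\rho=2+(|u_1|+|u_2|)H_m$. From $p^{-u}=1+O(\min(1,|u|\log p))$ we get
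\begin{align*}
\sum_{p\le z_m}\frac{(a_p+\beta_p)(b_p+\beta_p)}p&=(k+i\omega)^2\tau_m+O(\log\rho),\\
\sum_{p>z_m}\frac{a_pb_p}p&=\log\frac{\zeta(1+u_1+u_2)}{H_m}+O(\log\rho).
\end{align*}
Hence
\[
\mathcal D(u_1,u_2)\ll\Omega\rho^{O(1)}\Big(1+\frac1{|u_1+u_2|H_m}\Big).
\]
Since $\Re(u_1+u_2)H_m=2e^{-m^2}$, integrating gives $\EE[W|A_i|^2]\ll\Omega(H_i/H_m)^2m^2\ll\Omega e^{O(m)}$.

\emph{Proof of} (c). Take $\alpha=k$. By (a) we may assume that $Y$ is large. We may also assume $Y\le\log X$, since otherwise the sum is empty. Put $z=X^{4/Y}$. Let $m'\ge j_0$ be the least index of a block with $z_{m'}\le z$, and let $m'=J+1$ if there is none. Then $m'\ll\sqrt{\log Y}$.

Take the terms with $a\le2$ of the sum in \eqref{eq:sound}, and subtract the $\PP_j$ with $j\ge m'$ and $j\notin\JJ$. The result has the form
\[
\mathcal S=\sum_{p\le z}\frac{d_p\chi(p)}{\sqrt p}+\sum_{p^2\le z}\frac{d_p'\chi(p)^2}p,\qquad|d_p|,|d_p'|\le1 .
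\]
On the subtracted blocks $d_p\ll\log p/\log z$, so $\sum_p|d_p|/p\ll m'+\sum_{j\in\JJ}j$. For the characters being counted, \eqref{eq:sound} gives
\[
\Re\mathcal S\ge\tfrac34Y-m'^8-O(1)\ge Y/2 .
\]
We may therefore insert the factor $|2\mathcal S/Y|^{2h}$ with $h=\lfloor Y/400\rfloor$. As $z^{2h}\le X^{1/50}$, the error term is $O((2/Y)^{2h}X^{3/4})$, which is acceptable.

Put $\lambda=e^{800/\delta}$. Cauchy's estimate and Lemma \ref{lem:model} give
\[
\EE[W|\mathcal S|^{2h}]\le\frac{h!^2}{\lambda^{2h}}\max_{|\lambda_1|=|\lambda_2|=\lambda}\big|\EE[We^{\lambda_1\mathcal S+\lambda_2\overline{\mathcal S}}]\big|\ll\Big(\frac h\lambda\Big)^{2h}\Omega\,e^{O(m')}\prod_{j\in\JJ}e^{O(j)} .
\]
Since $(2h/(\lambda Y))^{2h}\ll e^{-4Y/\delta}$, this proves (c).
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

\subsection{A twisted first moment}
We weight each character by the number of prime factors of its conductor in a certain range. This lets us treat the root numbers as a bilinear form, in the manner of Heath-Brown and Patterson \cite{HBP}.

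Put $P=X^{1/2000}$ and $\omega_P(q)=\#\{p\mid q:P<p\le P^2\}$, which is at most $2000$ for $q\le X$. Fix a smooth $\Phi\ge0$, not identically zero, supported in $(1/2,1)$. In this section the model has $\varrho_p=p/(p+2)$ for $p\equiv1\pmod r$, and $\varrho_p=1$ otherwise. This is the proportion of elements prime to $p$ among the $n\in\OO'$ with $p^2\nmid N(n)$.

\begin{proposition}\label{prop:first}
There is a positive number $c_X\asymp1$ such that, for positive integers $a,b$ with $ab\le P$,
\[
\sum_\chi\omega_P(q)\Phi\Big(\frac qX\Big)L(\half,\chi)\chi(a)\overline\chi(b)=c_XX\sum_{m\ge1}\frac{\EE[\XX(ma)\overline\XX(b)]}{\sqrt m}+O(XP^{-1/3}).
\]
\end{proposition}

\begin{proof}
Use \eqref{eq:afe2} with $Y=X^{19/20}$.

\emph{The first term.} We sum over $n\in\OO'$, and detect square-free norms by $\sum_{d^2\mid N(n)}\mu(d)$. The terms with $d>P$ involve $O(X^{1+\eps}/P)$ elements $n$, each with weight $O(X^\eps)$. By Cauchy--Schwarz, \eqref{eq:ms} and \eqref{eq:princ}, they contribute $\ll X^{1+\eps}P^{-1/2}+X^\eps\sqrt{XY}$.

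For $d\le P$ and $P<p\le P^2$, apply Corollary \ref{cor:poisson} with
\[
\varphi(n)=\mathbf 1_{p\mid N(n)}\mathbf 1_{d^2\mid N(n)}\chi_n(a)\overline\chi_n(b),\qquad\ell=c_0abpd^2\ll P^5 .
\]
The total error is $\ll P^{38}\sqrt{XY}\log X\ll X/P$. The main term is a fixed positive multiple of
\[
X\sum_m\frac{1+O((m/Y)^{1/10})}{\sqrt m}\sum_{P<p\le P^2}\sum_{d\le P}\mu(d)\Av\big[\mathbf 1_{p\mid N(n)}\mathbf 1_{d^2\mid N(n)}\chi_n(ma)\overline\chi_n(b)\big].
\]
The two indicator functions are invariant under multiplication by invertible residues. So by (C3) the average vanishes unless $ma/b$ is an $r$-th power. Over such $m$ we have $\sum m^{-2/5}\ll1$. We may thus discard the $O$-term and complete the sum over $d$, at a cost of $O(XP^{-1+\eps})$.

The completed sum over $d$ is the density of those $n\in\OO'$ whose norm is square-free, divisible by $p$ and prime to $mab$. This is a fixed positive multiple of $(1-\varrho_p)\mathbf 1_{p\nmid m}\EE[\XX(ma)\overline\XX(b)]$. Since $p\nmid ab$, the terms with $p\mid m$ have $p^r\mid m$, and may be restored at a cost of $O(X/P)$. We obtain the stated main term, with $c_X\asymp\sum_{P<p\le P^2}(1-\varrho_p)\asymp1$.

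\emph{The second term.} We may restrict to $m\le X^{1/10}$. For each $p$ counted by $\omega_P(q)$, write $\chi=\chi_\pi\chi_n$ with $N(\pi)=p$. Then
\[
\tau(\chi)=\chi_\pi(N(n))\chi_n(p)\tau(\chi_\pi)\tau(\chi_n).
\]
Split the sum into $O(\log X)$ parts. In each part the parities of $\chi_\pi$ and $\chi_n$ are fixed, $P_1<p\le2P_1$ for some $P_1\in[P,P^2]$, and at most one $\pi$ lies above each $p$. Each part is
\[
\ll\sum_{n\in\OO'}\Big|\sum_\pi\sum_{m\le X^{1/10}}\frac{\gamma(\pi,m)}{\sqrt m}\chi_\pi(N(n))\chi_n(p)\overline\chi_n(m)\Phi\Big(\frac{pN(n)}X\Big)\mathcal W_\af\Big(\frac{mY}{pN(n)}\Big)\Big|,\qquad|\gamma|\le1 .
\]
Apply Cauchy--Schwarz in $n$ and open the square. This produces smooth sums over $N(n)\asymp X/P_1$ of the characters
\[
n\mapsto\chi_{\pi_1}\overline\chi_{\pi_2}(N(n))\,\chi_n(p_1m_2)\overline\chi_n(p_2m_1),
\]
whose moduli are $O(X^{1/4})$. By \eqref{eq:poisson}, such a sum is negligible unless the character is principal.

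On rational integers the character equals $(\chi_{\pi_1}\overline\chi_{\pi_2})^2$, by (C2). Since $r>2$, a principal character must have $\pi_1=\pi_2$. Then $m_1/m_2$ is an $r$-th power, by (C3). So each part is
\[
\ll\Big(\frac X{P_1}\Big)^{1/2}\Big(P_1\cdot\frac X{P_1}\log X\Big)^{1/2}\ll XP^{-1/2}\log X .\qedhere
\]
\end{proof}

\subsection{The mollifier}
Let $\phi_j$ be the convolution of $G$ with the indicator function of the interval $|x-2k\sigma_j|\le j^{2/3}$. Then $0\le\phi_j\le1$, and
\begin{equation}\label{eq:phi}
1-\phi_j(x)\ll e^{-j^{1/6}}\cosh\frac{x-2k\sigma_j}{\sqrt j},\qquad e^{(k-1)x}\phi_j(x)\le\exp\big(2k(k-1)\sigma_j+O(j^{2/3})\big).
\end{equation}
Write $\phi_j(x)=\int\widehat\phi_j(\omega)e^{i\omega x}d\omega$, so that $|\widehat\phi_j(\omega)|\le j^{2/3}e^{-\omega^2/2}$. Put $v=2k\tau_{j_0}$. Fix a smooth $\psi\ge0$ supported in $(-1,1)$ and equal to $1$ near $0$. Define
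\[
\MM_j(\xi)=\int_{-j^4}^{j^4}\widehat\phi_j(\omega)E_j\big((k+i\xi+i\omega)x_j-\PP_j\big)\,d\omega,\qquad\MM=\int\psi(\xi)e^{-i\xi v}\prod_{j=j_0}^J\MM_j(\xi)\,d\xi ,
\]
and put $\MM^0=\prod_j\MM_j(0)$. Both $\MM$ and $\MM^0$ satisfy \eqref{eq:length} with $m=j_0$.

Let $\xi$ be complex with $|\xi|\le2$. By \eqref{eq:E}, we have $|\MM_j(\xi)|\le\QQ_j$ for bad $j$. For good $j$ we have $|x_j|\le2j^7$, and so
\[
|e^{-i\xi x_j}\MM_j(\xi)|\le e^{(k-1/2)x_j}\big(\phi_j(x_j)+e^{-j^8/4}\big).
\]
Put $\phi=\prod_{j\text{ good}}(\phi_j(x_j)+e^{-j^8/4})$, so that $\phi\ll1$. The entire function $e^{-i\xi U}\prod_j\MM_j(\xi)$ is bounded by $e^{(k-1/2)U}\phi\QQ$ for $|\xi|\le2$. Cauchy's estimate and two integrations by parts therefore give
\begin{equation}\label{eq:Mbound}
\MM\ll\frac{e^{(k-1/2)U}\phi\QQ}{(1+|U-v|)^2},\qquad\MM^0\ll e^{(k-1/2)U}\QQ .
\end{equation}

\begin{lemma}\label{lem:first}
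We have $\sum_\chi|L(\half,\chi)\MM|\gg\ZZ$ and $\sum_\chi|L(\half,\chi)\MM^0|\gg Xe^{k^2T}$.
\end{lemma}

\begin{proof}
Put $\mathbb L_j=\prod_{p\in\mathscr I_j}(1-\XX(p)/\sqrt p)^{-1}$. By Proposition \ref{prop:first} and \eqref{eq:length},
\begin{equation}\label{eq:fm}
\sum_\chi\omega_P(q)\Phi\Big(\frac qX\Big)L(\half,\chi)\MM=c'X\int\psi(\xi)e^{-i\xi v}\prod_j\EE[\mathbb L_j\MM_j(\xi)]\,d\xi+O(XP^{-1/5}).
\end{equation}
Here $c'\ge c_X$, since each prime outside the blocks contributes a factor $1+\varrho_p/(p^{r/2}-1)$.

By \eqref{eq:EL4}, we may replace $\MM_j(\xi)$ in its expectation by $e^{(k+i\xi)x_j-\PP_j}\phi_j(x_j)$, with an error $O(e^{-j^2})$. By \eqref{eq:phi} and \eqref{eq:Efp}, replacing $\phi_j$ by $1$ then costs
\[
\ll e^{-j^{1/6}}\sum_\pm\exp\Big(\Big(k\pm\frac1{\sqrt j}\Big)^2\sigma_j\mp\frac{2k\sigma_j}{\sqrt j}\Big)\ll e^{-j^{1/6}}e^{k^2\sigma_j}.
\]
Another use of \eqref{eq:Efp} gives
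\[
\EE[\mathbb L_j\MM_j(\xi)]=e^{(k^2+2ik\xi)\sigma_j}\big(e^{-\xi^2\sigma_j}+O(\Delta_j)\big),\qquad\Delta_j=e^{-j^{1/6}}+\sum_{p\in\mathscr I_j}p^{-3/2}.
\]
The implied constant here does not depend on $j_0$, and $\sum_j\Delta_j$ is as small as we please for large $j_0$. The phases $e^{2ik\xi\sigma_j}$ cancel $e^{-i\xi v}$.

For $|\xi|\le J^{-1/2}$ we have $\xi^2\sigma_j\le5$. So the product of the last factors has real part at least $\half e^{-\xi^2\tau_{j_0}}$. For $J^{-1/2}\le|\xi|\le1$, each factor with $j\ge J/2$ has modulus at most $0.9$, and the product is $\ll0.9^{J/2}=o(T^{-1/2})$. Hence \eqref{eq:fm} has real part $\gg\ZZ$. As $\omega_P\Phi\ll1$, the first claim follows. The second follows from the same computation at $\xi=0$.
\end{proof}

\subsection{Completion of the proof}
Assume either that $\delta\le k\le2-\delta$, or that GRH holds. Put
\[
\lambda=\lambda(\chi)=\frac{e^{kU}\phi}{\QQ(1+|U-v|)^2},\qquad\RR=|L(\half,\chi)|e^{-U/2}.
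\]
By \eqref{eq:Mbound}, $L(\half,\chi)\MM\ll\lambda\QQ^2\RR$. We claim that
\begin{equation}\label{eq:two}
\sum_\chi\lambda\QQ^8(1+|U-v|)^{1/2}\ll\ZZ,\qquad\sum_\chi\lambda\RR^2\ll\ZZ .
\end{equation}
The first bound follows from Proposition \ref{prop:local}(a), on splitting the values of $U$ into unit intervals. Under GRH, the second follows in the same way from parts (a) and (c).

Now let $\delta\le k\le2-\delta$. For good $j$, the second bound in \eqref{eq:phi} still holds at $x=x_j$ with $\phi_j+e^{-j^8/4}$ in place of $\phi_j$. For bad $j$ we have $\QQ_j^{-1}\le2^{-\ell_j}\le e^{2k(k-1)\sigma_j}$. Multiplying these bounds over $j<m$, and using $|U-U_m|\le2m^8$, we get
\[
\lambda e^{-U}\ll\exp\big(2k(k-1)m^2+O(m^{5/3})\big)\frac{e^{(k-1)U_m}}{(1+|U_m-v|)^2}\qquad(j_0\le m\le J+1).
\]
With $m=\max(i+2,j_0)$, Proposition \ref{prop:local}(b) gives
\[
\sum_\chi\lambda e^{-U}|A_i|^2\ll\ZZ\exp\big(-k(2-k)m^2+O(m^{5/3})\big).
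\]
With $m=J+1$, the bound \eqref{eq:Astar} gives
\[
\sum_\chi\lambda e^{-U}A_*^2\ll\ZZ\exp\big((3\eta-k(2-k)+o(1))T\big).
\]
Since $k(2-k)\ge\delta=10\eta$, the second bound in \eqref{eq:two} follows from \eqref{eq:dec} and Minkowski's inequality.

For a set $\mathcal A$ of characters write $\lambda(\mathcal A)=\sum_{\chi\in\mathcal A}\lambda(\chi)$. By \eqref{eq:two} and H\"older's inequality,
\begin{equation}\label{eq:holder}
\sum_{\chi\in\mathcal A}|L(\half,\chi)\MM|\ll\ZZ^{3/4}\lambda(\mathcal A)^{1/4}.
\end{equation}
Let $C_3$ be a large constant. By \eqref{eq:two}, the set where $\RR>C_3$ or $|U-v|>C_3$ has $\lambda$-measure $O(\ZZ C_3^{-1/2})$. So it contributes $O(\ZZ C_3^{-1/8})$ to $\sum|L(\half,\chi)\MM|$. The set where $\RR<1/C_3$ contributes $O(\ZZ/C_3)$.

By Lemma \ref{lem:first} and \eqref{eq:holder}, the remaining set $\mathcal A$ has $\lambda(\mathcal A)\gg\ZZ$. Recall that $v=2kT+O(1)$. On $\mathcal A$ we therefore have $\lambda\ll e^{2k^2T}$ and $\log|L(\half,\chi)|=kT+O(1)$. Hence, for a suitable $C=C(\delta)$,
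\[
\#\big\{\chi:\ \big|\log|L(\half,\chi)|-kT\big|\le C/2\big\}\gg Xe^{-k^2T}/\sqrt T .
\]
Apply this with $\delta/2$ in place of $\delta$ and with $k=(V+C/2)/T$. This proves Theorem \ref{thm:lower}.\qed

\section{Proof of Theorems \ref{thm:upper} and \ref{thm:main}}

Put $k=V/T$, so that $\ZZ e^{-2kV}=Xe^{-V^2/T}/\sqrt T$.

First let $\delta\le k\le1-\delta$. By \eqref{eq:dec}, if $|L(\half,\chi)|\ge e^V$, then either $A_*\ge e^V/4$, or $|A_i|\ge e^V/(8(i+1)^2)$ for some $i<I$. By \eqref{eq:Astar}, the first case occurs for $\ll Xe^{(3\eta-2k)T}\ll\ZZ e^{-2kV}$ characters.

For a given $i$ put $m=\max(i+2,j_0)$. By Proposition \ref{prop:local}(a) and (b), the number of characters in the second case is at most
\begin{align*}
\sum_{U_m\ge2V}1+64m^4e^{-2V}\sum_{U_m<2V}|A_i|^2&\ll\ZZ e^{-k^2m^2+O(m)}\sum_{u=0}^\infty\Big(e^{-k(2V+u)}+e^{-2V+(1-k)(2V-u)}\Big)\\
&\ll\ZZ e^{-2kV}e^{-k^2m^2+O(m)}.
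\end{align*}
Summing over $i$ proves the unconditional part of Theorem \ref{thm:upper}.

Now assume GRH. The bound is trivial for $V\le\sqrt T$, so let $T^{-1/2}\le k\le1/\delta$. By Proposition \ref{prop:local}(a), there are $O(\ZZ e^{-2kV}/k)$ characters with $U\ge2V$. For an integer $u\ge0$, consider the characters with $\log|L(\half,\chi)|\ge V$ and $u<2V-U\le u+1$. By part (c) with $Y=u/2$, their number is
\[
\ll\ZZ e^{-k(2V-u)}e^{-3u/(2\delta)}.
\]
Summing over $u$ completes the proof of Theorem \ref{thm:upper}.

For $V\ge0$ we have
\[
\int_V^\infty e^{-u^2/T}du\asymp\frac T{V+\sqrt T}\,e^{-V^2/T}.
\]
So the upper bound in Theorem \ref{thm:main} is Theorem \ref{thm:upper}. For the lower bound, apply Theorem \ref{thm:lower}, with $\delta/2$ in place of $\delta$, at the points $V+2Ca$ for the integers $0\le a\le T/(V+\sqrt T)$. The resulting intervals are disjoint, and $e^{-u^2/T}\asymp e^{-V^2/T}$ on all of them.\qed

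\section{Proof of Theorem \ref{thm:mom}}

We first remove the localization from Proposition \ref{prop:local}. Take $\delta$ small in terms of $k$. For each integer $v$, apply part (a) with $k\pm T^{-1/2}$ in place of $k$, choosing the sign of $v-2kT$. This gives
\[
\sum_{|U-v|\le1}e^{kU}\QQ^8\ll\ZZ e^{-|v-2kT|/\sqrt T}.
\]
In the same way, part (b) with $1\pm T^{-1/2}$ in place of $k$ gives
\[
\sum_{|U_m-v|\le1}|A_i|^2\ll\frac X{\sqrt T}e^{T-m^2+O(m)}e^{-|v-2(T-m^2)|/\sqrt T}.
\]
Sum both bounds over $v$. For the second, use also \eqref{eq:dec}, \eqref{eq:Astar}, Minkowski's inequality and a dyadic decomposition. We obtain
\begin{equation}\label{eq:global}
\sum_\chi e^{kU}\QQ^8\ll Xe^{k^2T},\qquad\sum_{\chi\in\FF(X)}|L(\half,\chi)|^2\ll X\log X .
\end{equation}
The latter is the upper bound for $k=1$.

Let $k\ge1$. By \eqref{eq:Mbound}, $|\MM^0|^{2k/(2k-1)}\ll e^{kU}\QQ^2$. So Lemma \ref{lem:first}, H\"older's inequality and \eqref{eq:global} give
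\[
Xe^{k^2T}\ll\sum_\chi|L(\half,\chi)\MM^0|\ll\Big(\sum_\chi|L(\half,\chi)|^{2k}\Big)^{1/(2k)}\big(Xe^{k^2T}\big)^{1-1/(2k)}.
\]
This is the lower bound for $k\ge1$.

Finally let $0<k<1$, and take $\delta=\min(k,1-k)/2$. We have
\[
\sum_{\chi\in\FF(X)}|L(\half,\chi)|^{2k}=2k\int_{-\infty}^\infty e^{2kV}\NN(V,X)\,dV .
\]
By Theorem \ref{thm:main}, the range $\delta T\le V\le(1-\delta)T$ contributes $\asymp Xe^{k^2T}$. The range $V<\delta T$ contributes $O(Xe^{2k\delta T})$. For $V>(1-\delta)T$ we use $\NN(V,X)\ll Xe^{T-2V}$, which follows from \eqref{eq:global}, and get $O(Xe^{T-2(1-k)(1-\delta)T})$. Both of these are $O(Xe^{k^2T})$ by the choice of $\delta$. This completes the proof.\qed

\end{document}
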